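\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\op}{\mathrm{op}}\newcommand{\perf}{\mathrm{perf}}
\newcommand{\dg}{\mathrm{dg}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tate}{\mathrm{Tate}}\newcommand{\too}{\longrightarrow}

\begin{document}
\title{Noncommutative Betti cohomology via Hermitian forms}
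\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a purely algebraic construction of a Betti cohomology theory for dg categories, with coefficients in $\bbZ[1/2]$. It is the Witt theory of the tensor product of a dg category with its conjugate opposite. We prove that it is a homotopy invariant localizing invariant, and that it is rigid under extensions of real closed fields for every dg category, without passing to finite coefficients. On complex varieties it agrees with topological $K$-theory. As applications, we obtain an algebraic description of the rational structure on the periodic cyclic homology of admissible subcategories, and an algebraic criterion for homological equivalence.
\end{abstract}
\maketitle

\section{Introduction}

Let $l/k$ be an extension of algebraically closed fields of characteristic zero and $\cA$ a dg $k$-linear category. Building on Suslin \cite{Suslin}, Tabuada \cite{Rigidity} proved that base-change yields isomorphisms
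\begin{equation}\label{eq:known}
K_\ast(\cA;\bbZ/n)\simeq K_\ast(\cA\otimes_kl;\bbZ/n)\qquad
K_0(\cA)/_{\!\sim\mathrm{num}}\simeq K_0(\cA\otimes_kl)/_{\!\sim\mathrm{num}}\,,
\end{equation}
the second one for $\cA$ smooth and proper. For a complex variety, these two rigid invariants are approximations to topological $K$-theory. The first recovers it modulo $n$ in high degrees. The second has integer coefficients, but sees only algebraic classes.

The theory of noncommutative Hodge structures \cite{KKP,Kaledin} requires the whole topological $K$-theory lattice. Blanc \cite{Blanc} defined such an invariant $K^{\mathrm{top}}(\cA)$ over $\bbC$, by taking the topological realization of a presheaf of algebraic $K$-theory spectra and inverting the Bott element. This uses the Euclidean topology of all complex affine schemes.

We show that, away from the prime $2$, there is an algebraic theory which is rigid in the sense of \eqref{eq:known} and which contains all the transcendental classes. Its only inputs are the dg category and an involution of the base field. Its classes are represented by self-dual perfect modules, and its intersection numbers are signatures.

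\subsection*{Statement of results}
Let $R$ be a real closed field and $C:=R(\sqrt{-1})$. Every algebraically closed field of characteristic zero has this form. Given a dg $C$-linear category $\cA$, write $\overline{\cA}$ for its conjugate. The \emph{Hermitian square} of $\cA$ is
$$N\cA:=\cA\otimes_C\overline{\cA}^{\,\op}\,.$$
Exchanging the two factors defines a $C$-antilinear duality on $N\cA$:
\begin{equation}\label{eq:duality}
(x,y)^\vee:=(y,x)\qquad (f\otimes\overline g)^\vee:=(-1)^{|f||g|}\,g\otimes\overline f\,.
\end{equation}
No duality on $\cA$ itself is needed. The triangulated category $\cD_c(N\cA)$ of perfect modules inherits this duality, and so it has Balmer--Witt groups. Set
$$B^n(\cA):=W^n(\cD_c(N\cA))\otimes\bbZ[1/2]\qquad n\in\bbZ\,.$$
These are the homotopy groups $\pi_{-n}$ of a spectrum $B(\cA)$; see \S\ref{sub:Witt}. Since the object $(x,x)$ is self-dual, every perfect $\cA$-module $M$ has a class $[M]\in B^0(\cA)$. For a variety $X$, we abbreviate $B^n(\perf_\dg(X))$ to $B^n(X)$.

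\begin{theorem}\label{thm:main}
The following holds:
\begin{itemize}
\item[(i)] The functor $B$ is a localizing invariant: it inverts Morita equivalences, preserves filtered colimits, and sends short exact sequences of dg categories to distinguished triangles. It has external products, and $B^\ast(C)=\bbZ[1/2][\beta^{\pm1}]$ with $\beta$ of degree $2$.
\item[(ii)] Given an extension of real closed fields $R'/R$ and any dg $C$-linear category $\cA$, base-change to $C':=R'(\sqrt{-1})$ and to $C[t]$ induces isomorphisms
$$B^\ast(\cA)\stackrel{\simeq}{\too}B^\ast(\cA\otimes_CC')\qquad
B^\ast(\cA)\stackrel{\simeq}{\too}B^\ast(\cA[t])\,.$$
Here the Hermitian square of $\cA\otimes_CC'$ is formed over $C'$.
\item[(iii)] When $R=\bbR$, there is for every quasi-projective complex variety $X$, possibly singular, a natural isomorphism of graded rings
\begin{equation}\label{eq:comparison}
c_X\colon B^\ast(X)\stackrel{\simeq}{\too}KU^\ast(X(\bbC))[1/2]\,.
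\end{equation}
It sends the class of an algebraic vector bundle to the class of the underlying topological bundle.
\end{itemize}
\end{theorem}

Item (ii) is a special case of a rigidity theorem for the Witt groups of all dg categories with duality; see Theorem \ref{thm:Witt}. It involves no smoothness, properness or connectivity assumption.

\begin{remark}[Earlier work]
Item (iii) is deduced from the comparison between Witt groups and the $KO$-theory of real points, applied to the Weil restriction of $X$. This comparison is due to Brumfiel \cite{Brumfiel}, following Mah\'e, and was extended by Karoubi--Schlichting--Weibel \cite{KSW}. In commutative motivic homotopy theory, the real realization was described algebraically by Bachmann \cite{Bachmann}, and norms were constructed by Bachmann--Hoyois \cite{BH}. For norms of noncommutative motives, see \cite{Weil,HR}. The exactness in item (i) is analogous to that of the Tate diagonal \cite{NS}. The proof of item (ii) follows Suslin's reduction to curves, which Yagunov \cite{Yagunov} adapted to non-oriented theories such as Witt groups. Those arguments take homotopy invariance as an input. We use instead a Hermitian version of Tate's approach to residues \cite{Tate}, and obtain homotopy invariance as a consequence. To our knowledge, the invariant $B$ has not been considered before.
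\end{remark}

\begin{remark}[Limitations]
The lattice conjecture of \cite{Blanc} predicts that $K^{\mathrm{top}}(\cA)\otimes\bbC\simeq HP(\cA)$ for every smooth proper $\cA$. We prove neither this conjecture nor its analogue for $B$. We compare $B$ with $K^{\mathrm{top}}$ only for varieties and for admissible subcategories, and we make no claim at the prime $2$.
\end{remark}

\begin{example}[Transcendental classes]
Let $X$ be a projective K3 surface of Picard number $\rho$. Its numerical Grothendieck group has rank $\rho+2$, whereas $B^0(X)$ has rank $24$. Up to powers of $2$, the remaining classes are represented by Hermitian perfect complexes on $X\times\overline X$. Similarly, for a smooth projective curve $X$ of genus $g$ we have $B^1(X)\simeq\bbZ[1/2]^{2g}$.
\end{example}

\begin{example}[Varieties over $\overline\bbQ$]
Let $R$ be the field of real algebraic numbers and $X$ a quasi-projective variety over $C=\overline\bbQ$. Items (ii)--(iii) give $B^\ast(X)\simeq KU^\ast(X(\bbC))[1/2]$. Thus the complexes which represent topological classes, and the relations between them, can all be defined over $\overline\bbQ$.
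\end{example}

\section{Applications}

\subsection*{Betti realization}
By Theorem \ref{thm:main}(i) and the universal property of noncommutative motives \cite[\S8]{book}, the functor $B$ induces a triangulated functor from the category $\mathrm{NMix}(C)$ of noncommutative mixed motives to the homotopy category of spectra. Call a dg $\bbC$-linear category \emph{geometric} if it is Morita equivalent to an admissible subcategory of $\perf_\dg(X)$, with $X$ smooth and projective. Kuznetsov components of Fano varieties are examples. On such categories, $B$ has the properties expected of Betti cohomology:

\begin{theorem}\label{thm:lattice}
Let $R=\bbR$ and let $\cA$ be geometric.
\begin{itemize}
\item[(i)] The $\bbZ[1/2]$-module $B^n(\cA)$ is finitely generated. Modulo torsion, it is naturally isomorphic to $K^{\mathrm{top}}_{-n}(\cA)[1/2]$. In particular, $B^n(\cA)\otimes\bbC\simeq HP_{-n}(\cA)$.
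\item[(ii)] For every dg $\bbC$-linear category $\cB$, the external product is an isomorphism
$$B^\ast(\cB)_\bbQ\otimes_{\bbQ[\beta^{\pm1}]}B^\ast(\cA)_\bbQ\stackrel{\simeq}{\too}B^\ast(\cB\otimes\cA)_\bbQ\,.$$
\end{itemize}
\end{theorem}

\subsection*{Homological equivalence}
When $\cA$ is proper, the $\Hom$ dg functor from $\cA^\op\otimes\cA$ to $\perf_\dg(C)$ induces a pairing
\begin{equation}\label{eq:pairing}
B^n(\cA^\op)\times B^{-n}(\cA)\too B^0(C)=\bbZ[1/2]\,.
\end{equation}
Its value on two self-dual modules is the signature of their derived tensor product over $N\cA$. Rational, algebraic and numerical equivalence of cycles are defined algebraically. The next result gives such a description of homological equivalence.

\begin{theorem}\label{thm:cycles}
The following holds:
\begin{itemize}
\item[(i)] For every dg $C$-linear category $\cA$, the assignment $M\mapsto[M]$ defines a homomorphism $K_0(\cA)\to B^0(\cA)$ which vanishes on algebraically trivial classes. When $\cA$ is proper, \eqref{eq:pairing} extends the Euler pairing.
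\item[(ii)] A perfect complex $E$ on a smooth projective complex variety $X$ satisfies $\mathrm{ch}(E)=0$ in $H^\ast(X(\bbC),\bbQ)$ if and only if the orthogonal sum of some positive number of copies of the Hermitian complex $E\boxtimes\overline E^\vee$ on $X\times\overline X$ is metabolic.
\end{itemize}
\end{theorem}

\section{Preliminaries}

\subsection{Dg categories}
We follow the conventions of \cite{book}. All dg categories are small. We write $\cD(\cA)$ for the derived category of $\cA$ and $\cD_c(\cA)$ for its subcategory of compact objects. Up to Morita equivalence, a \emph{short exact sequence} has the form $\cA\to\cB\to\cB/\cA$, where $\cA\subset\cB$ is full and $\cB/\cA$ is the dg quotient. Over a field, tensoring with a dg category preserves Morita equivalences and short exact sequences; see \cite[\S1.6]{Drinfeld}.

\subsection{Witt groups}\label{sub:Witt}
Let $\cT$ be a $\bbQ$-linear triangulated category with duality. Balmer's group $W^n(\cT)$ consists of the objects with a nondegenerate symmetric form for the $n$-shifted duality, modulo the \emph{metabolic} ones, i.e., those admitting a Lagrangian \cite{Balmer}. These groups are $4$-periodic and commute with filtered colimits.

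Given an $R$-linear dg category with duality $\cP$, we write
$$W^n(\cP):=W^n(\cD_c(\cP))\otimes\bbZ[1/2]\,.$$
\emph{From now on $2$ is inverted in all Witt groups.} We use three standard facts:
\begin{itemize}
\item[(W1)] A thick subcategory $\cT'\subset\cT$ stable under the duality gives a long exact sequence relating the Witt groups of $\cT'$, $\cT$ and $\cT/\cT'$; see \cite[\S6]{Balmer}.
\item[(W2)] Since $2$ is inverted, idempotent completion does not change the Witt groups; see \cite[App.~A]{HS}.
\item[(W3)] There is a spectrum $L(\cP)[1/2]$, functorial in $\cP$, whose $(-n)$-th homotopy group is $W^n(\cP)$. Duality-preserving short exact sequences give distinguished triangles of these spectra, and the tensor product of dg categories with duality gives external products; see \cite[\S\S5--7]{Schlichting} and (W2).
\end{itemize}
The duality \eqref{eq:duality} is strictly functorial in $\cA$. Hence $B(\cA):=L(N\cA)[1/2]$ defines a functor from dg $C$-linear categories to spectra.

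The following known lemma is used twice below.

\begin{lemma}\label{lem:metabolic}
Assume that $\cT$ is generated, up to direct summands, by a triangulated subcategory $\cT'$ and its dual $\cT'^\vee$, and that $\Hom(\cT',\cT'^\vee)=0$. Then $W^\ast(\cT)=0$.
\end{lemma}
\begin{proof}
By (W2), we may assume that $\cT'$ and $\cT'^\vee$ form a semi-orthogonal decomposition of $\cT$. Each object $M$ then fits into a functorial triangle $M'\to M\to M''\to M'[1]$ with $M'\in\cT'$ and $M''\in\cT'^\vee$. The dual triangle is the one attached to $M^\vee$. Hence a nondegenerate symmetric form on $M$ extends uniquely to an isomorphism between the triangle and its dual. By uniqueness, this isomorphism is symmetric. So $M'$ is a Lagrangian. The same argument applies to the shifted dualities.
\end{proof}

\subsection{Real varieties}\label{sub:real}
Let $Y$ be an affine $R$-scheme of finite type and $R'/R$ an extension of real closed fields. We use the following facts:
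\begin{itemize}
\item[(R1)] Two points in the same semialgebraically connected component of $Y(R)$ are joined by a semialgebraic path. Each semialgebraically connected component of $Y(R')$ contains a point of $Y(R)$; see \cite[\S2.5 and \S5.3]{BCR}.
\item[(R2)] Let $\overline Z$ be a smooth projective connected $R$-curve. Then $\overline Z(R)$ is a disjoint union of semialgebraic circles. Let $\Sigma\subset\overline Z(R)$ be finite, and assign signs to the components of $\overline Z(R)\setminus\Sigma$ so that the sign changes at each point of $\Sigma$. Then some nonzero rational function has these signs outside a finite set. This is due to Witt for $R=\bbR$ and to Knebusch \cite{Knebusch} in general.
\end{itemize}

\section{Proof of Theorem \ref{thm:main}}

\subsection*{Proof of item (i)}
The functor $\cA\mapsto N\cA$ preserves Morita equivalences and filtered colimits, and hence so does $B$. The external products come from (W3) and the duality-preserving dg functor
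$$N\cA\otimes_RN\cB\too N\cA\otimes_CN\cB=N(\cA\otimes_C\cB)\,.$$
The category $NC$ is the field $C$ with its conjugation. Its odd Witt groups vanish, and the signature identifies $B^0(C)$ with $\bbZ[1/2]$. The skew-Hermitian form $\langle\sqrt{-1}\rangle$ defines a class $\beta\in B^2(C)$. Its square is $\pm1$ under $4$-periodicity, so $\beta$ is invertible.

The functor $N$ is quadratic and does not preserve short exact sequences. It remains to show that $B$ nevertheless does.

\begin{proposition}\label{prop:localization}
For every full dg subcategory $\cA\subset\cB$, the sequence $B(\cA)\to B(\cB)\to B(\cB/\cA)$ gives a distinguished triangle.
\end{proposition}
\begin{proof}
Let $\cS\subset N\cB$ be the full dg subcategory of those $(x,y)$ with $x\in\cA$ or $y\in\cA$. It is stable under the duality. Taking the quotient in one variable at a time shows that
\begin{equation}\label{eq:ses}
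\cS\too N\cB\too N(\cB/\cA)
\end{equation}
is a short exact sequence. By (W1) and (W3), it therefore suffices to prove that the Witt groups of $\cT:=\cD_c(\cS)/\cD_c(N\cA)$ vanish.

Let $\Gamma_1$, resp. $\Gamma_2$, be the right adjoint projection of $\cD(N\cB)$ onto the localizing subcategory generated by the objects $(x,y)$ with $x\in\cA$, resp. $y\in\cA$. The functor $\Gamma_1$ is the tensor product with the bimodule $\cB\otimes^{\bf L}_\cA\cB$ in the first variable, and $\Gamma_2$ is the analogous tensor product in the second variable. Hence they commute, and $\Gamma_1\Gamma_2$ is the projection onto $\cD(N\cA)$.

Let $M_1$ and $M_2$ be compact objects with $\Gamma_1M_1\simeq M_1$ and $\Gamma_2M_2\simeq M_2$. Then
\begin{align*}
\Hom_\cT(M_1,M_2)&\simeq\Hom(M_1,\mathrm{cone}(\Gamma_1\Gamma_2M_2\to M_2))\\
&\simeq\Hom(M_1,\mathrm{cone}(\Gamma_1M_2\to M_2))=0\,.
\end{align*}
The objects of these two types generate $\cT$ and are exchanged by the duality. Lemma \ref{lem:metabolic} now gives $W^\ast(\cT)=0$.
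\end{proof}

\subsection*{Proof of item (ii)}
We prove a more general statement. In this subsection, commutative $R$-algebras carry the trivial involution.

\begin{theorem}\label{thm:Witt}
For every $R$-linear dg category with duality $\cP$ and every extension of real closed fields $R'/R$, the homomorphisms $W^\ast(\cP)\to W^\ast(\cP\otimes_RR')$ and $W^\ast(\cP)\to W^\ast(\cP[t])$ are invertible.
\end{theorem}

This implies item (ii). Indeed, $N(\cA\otimes_CC')=N\cA\otimes_RR'$, and $N(\cA[t])=N\cA\otimes_RR[x,y]$ with $t=x+\sqrt{-1}\,y$.

The first step is to allow certain infinite-dimensional coefficients. Let $\Tate$ be the $R$-linear category of topological vector spaces of the form $V\oplus V'^\ast$, with $V$ and $V'$ discrete of at most countable dimension. Morphisms are the continuous linear maps, and the duality is the continuous dual. It exchanges discrete and linearly compact spaces. The basic example is $R(\!(t)\!)$. Every closed subspace of such a space is a direct summand.

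\begin{lemma}\label{lem:Tate}
The inclusion of the object $R$ into $\Tate$ induces an isomorphism $W^\ast(\cP)\simeq W^\ast(\cP\otimes_R\Tate)$.
\end{lemma}
\begin{proof}
The dg functor $\cP\to\cP\otimes_R\Tate$ is fully faithful. In the dg quotient, the complex of morphisms from $(x,V)$ to $(x',V')$ is quasi-isomorphic to
$$\cP(x,x')\otimes_R\mathrm{cone}\big(V^\ast\otimes_RV'\to\Hom(V,V')\big)\,.$$
Suppose that $V$ is linearly compact and $V'$ is discrete. Then every continuous map $V\to V'$ has finite rank, so this complex is acyclic. Lemma \ref{lem:metabolic} therefore applies to the quotient, and we conclude by (W1).
\end{proof}

Let $\cO$ be a commutative $R$-algebra. A \emph{symmetric Tate $\cO$-module} is an object $V$ of $\Tate$ with a symmetric isomorphism $V\simeq V^\ast$ and an action of $\cO$ by continuous self-adjoint operators. This is the same as a duality-preserving functor $\cO\to\Tate$. By Lemma \ref{lem:Tate}, it induces a homomorphism
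$$\theta_V\colon W^\ast(\cP\otimes_R\cO)\too W^\ast(\cP\otimes_R\Tate)\simeq W^\ast(\cP)\,.$$
This construction is additive for orthogonal sums, and changing the sign of the form changes the sign of $\theta_V$.

\begin{lemma}\label{lem:isotropic}
If $\Lambda\subset V$ is a closed $\cO$-submodule with $\Lambda\subset\Lambda^\perp$, then $\theta_V=\theta_{\Lambda^\perp/\Lambda}$.
\end{lemma}
\begin{proof}
Form the orthogonal sum of $V$ and $\Lambda^\perp/\Lambda$, the latter with the opposite form. The diagonal copy of $\Lambda^\perp$ in this sum is its own orthogonal. So it is enough to prove that $\theta_V=0$ when $\Lambda=\Lambda^\perp$.

In that case $0\to\Lambda\to V\to\Lambda^\ast\to0$ is a sequence of $\cO$-modules which is split exact in $\Tate$. By (W2), the group $W^n(\cP\otimes_R\cO)$ is generated over $\bbZ[1/2]$ by twisted complexes $M$ with a nondegenerate form. By averaging, the form can be taken strictly symmetric. We obtain a degreewise split exact sequence
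$$0\too M\otimes_\cO\Lambda\too M\otimes_\cO V\too M\otimes_\cO\Lambda^\ast\too0$$
of twisted complexes over $\cP\otimes_R\Tate$. The product form vanishes on the first term, and induces a homotopy equivalence between the third term and the dual of the first. Hence $M\otimes_\cO V$ is metabolic.
\end{proof}

\begin{proposition}\label{prop:points}
Let $Y=\mathrm{Spec}(\cO)$ be of finite type over $R$. If $p,q\in Y(R)$ lie in the same semialgebraically connected component, then the homomorphisms $p^\ast,q^\ast\colon W^\ast(\cP\otimes_R\cO)\to W^\ast(\cP)$ agree.
\end{proposition}
\begin{proof}
Join $p$ to $q$ by a semialgebraic path. After subdivision, each nonconstant piece is injective, lies on an irreducible curve of $Y$, and meets the singular points of that curve at most at its endpoints. Such a piece lifts to the normalization. We may therefore assume that $Y=Z$ is a smooth connected affine curve, and that $p\neq q$ are the endpoints of a closed arc $J\subset Z(R)$.

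Let $\overline Z$ be the smooth compactification of $Z$ and $F$ its function field. Given a closed point $z\in\overline Z$, write $F_z$ for the completion, $\widehat\cO_z$ for its valuation ring, $\kappa(z)$ for the residue field, and $\pi$ for a uniformizer. For a nonzero rational $1$-form $\eta$, the pairing
$$(a,b)\mapsto\mathrm{tr}_{\kappa(z)/R}\,\mathrm{Res}_z(ab\,\eta)$$
makes $F_z$ a symmetric Tate $\cO$-module. Let $\theta(z,\eta)$ be the associated homomorphism. Note that it is defined also for $z\notin Z$. It has the following properties.

\smallskip
(a) \emph{If $S\subset\overline Z$ is a finite set of closed points containing $\overline Z\setminus Z$ and the zeros and poles of $\eta$, then $\sum_{z\in S}\theta(z,\eta)=0$.}
The form $\eta$ trivializes $\Omega^1$ on $\overline Z\setminus S$. Hence, by the residue theorem and Serre duality, the discrete $\cO$-submodule $\Gamma(\overline Z\setminus S,\cO_{\overline Z})$ of $\bigoplus_{z\in S}F_z$ is its own orthogonal. Now apply Lemma \ref{lem:isotropic}.

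\smallskip
(b) \emph{If $z\in Z$ and $\mathrm{ord}_z(\eta)=2m$, then $\theta(z,\eta)=0$.}
Indeed, the $\cO$-submodule $\pi^{-m}\widehat\cO_z$ is its own orthogonal.

\smallskip
(c) \emph{If $z\in Z(R)$ and $\mathrm{ord}_z(\eta)=2m-1$, then $\theta(z,\eta)=\pm z^\ast$, with a sign independent of $\cP$.}
Take $\Lambda=\pi^{1-m}\widehat\cO_z$, so that $\Lambda^\perp=\pi^{-m}\widehat\cO_z$. The quotient $\Lambda^\perp/\Lambda$ is a line on which $\cO$ acts through $z$, and its form is isometric to $\langle\pm1\rangle$.

\smallskip
(d) \emph{If $u\in F^\times$ and $-u$ is a square in $F_z$, then $\theta(z,\eta)+\theta(z,u\eta)=0$.}
Multiplication by $\sqrt{-u}$ is an isometry between the forms attached to $u\eta$ and $-\eta$. Taking $u=1$, we see that $\theta(z,\eta)=0$ whenever $\kappa(z)\neq R$.

\smallskip
By (R2), there is an $f\in F^\times$ which, outside a finite set, is positive on $J$ and negative on $\overline Z(R)\setminus J$. Its order is odd at $p$ and $q$, and even at every other real point. In particular, $-f$ is a square in $F_z$ for every real point $z\notin J$.

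There is also a nonzero rational $1$-form $\eta$ of even order at every point of $J$. To find one, start with any nonzero form and let $\Sigma$ be the set of points of $J$ where its order is odd. If $\Sigma$ has odd cardinality, add a point of the same circle lying outside $J$. Then multiply the form by a function which changes sign exactly at $\Sigma$.

Apply (a) to $\eta$ and to $f\eta$ with a common set $S$, and add the two relations. By (d), the points outside $J$ contribute zero. By (b), so do the interior points of $J$. By (b) and (c), what remains is a relation $\epsilon_pp^\ast+\epsilon_qq^\ast=0$, with signs $\epsilon_p,\epsilon_q$ independent of $\cP$. Evaluating it on $\langle1\rangle$ in the case $\cP=R$ gives $\epsilon_p=-\epsilon_q$. Hence $p^\ast=q^\ast$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Witt}]
We have $W^\ast(\cP\otimes_RR')=\mathrm{colim}\,W^\ast(\cP\otimes_R\cO)$, where $\cO$ runs through the finitely generated $R$-subalgebras of $R'$. By (R1), each such $\cO$ admits a homomorphism to $R$. Hence $W^\ast(\cP)$ injects into each term, and so into the colimit.

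For surjectivity, let $\alpha\in W^\ast(\cP\otimes_R\cO)$ and $Y:=\mathrm{Spec}(\cO)$. The inclusion $\cO\subset R'$ is a point $q\in Y(R')$. By (R1), its component contains a point $p\in Y(R)$. Apply Proposition \ref{prop:points} over $R'$ to the dg category $\cP\otimes_RR'$, the scheme $Y_{R'}$, and the base-change of $\alpha$. It shows that the image of $\alpha$ in $W^\ast(\cP\otimes_RR')$ is the base-change of $p^\ast\alpha\in W^\ast(\cP)$.

Finally, apply Proposition \ref{prop:points} to $\cP[t]$ and the affine line. It shows that the evaluations at $s=0$ and $s=1$ agree on $W^\ast(\cP[t,s])$. Precompose them with the substitution $t\mapsto st$. We find that the identity of $W^\ast(\cP[t])$ is induced by $t\mapsto0$. Hence the split injection $W^\ast(\cP)\to W^\ast(\cP[t])$ is surjective.
\end{proof}

\subsection*{Proof of item (iii)}
Let $Y$ be the Weil restriction of $X$ from $\bbC$ to $\bbR$. It is a quasi-projective real variety with $Y(\bbR)=X(\bbC)$ and $Y_\bbC=X\times\overline X$. Let $\sigma$ be the conjugation of $Y_\bbC$. Write $W_h^\ast(Y)$ for the Witt groups of $\perf(Y_\bbC)$ with the Hermitian duality $E\mapsto\sigma^\ast E^\vee$.

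\begin{lemma}\label{lem:Weil}
There is a natural ring isomorphism $B^\ast(X)\simeq W_h^\ast(Y)$ which sends $[E]$ to the class of $E\boxtimes\overline E^\vee$.
\end{lemma}
\begin{proof}
Present $\perf_\dg(X)$ as $\cB/\cA$, where $\cB$ consists of the bounded complexes of vector bundles and $\cA$ of the acyclic ones. The assignment $(E,E')\mapsto E\boxtimes\overline{E'}^\vee$ is a dg functor from $N\cB$ to complexes of vector bundles on $Y_\bbC$. It is compatible with dualities, pull-backs and tensor products. It sends the subcategory $\cS$ of \eqref{eq:ses} to acyclic complexes. Hence it induces a duality-preserving functor $\cD_c(N(\cB/\cA))\to\perf(X\times\overline X)$. This functor is an equivalence by the K\"unneth theorem for perfect complexes \cite[Thm.~1.2]{BFN}.
\end{proof}

Choose a compact deformation retract $T\subset Y(\bbR)$. Let $W^\ast(T)$, resp. $W_h^\ast(T)$, be the Witt groups of the ring of continuous real functions on $T$, resp. of the ring of continuous complex functions with its conjugation. Restriction of vector bundles gives ring homomorphisms
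$$\gamma\colon W^\ast(Y)\too W^\ast(T)\qquad\gamma_h\colon W_h^\ast(Y)\too W_h^\ast(T)\,.$$
We use two published theorems. First, the $L$-theory and the topological $K$-theory of $C^\ast$-algebras are naturally and multiplicatively isomorphic after inverting $2$; see \cite{LNS}. This gives $W^\ast(T)\simeq KO^\ast(T)[1/2]$ and a ring isomorphism
$$s\colon W_h^\ast(T)\stackrel{\simeq}{\too}KU^\ast(T)[1/2]\,.$$
In degree zero, $s$ sends a Hermitian bundle to its positive part minus its negative part. Second, $\gamma$ is an isomorphism in all degrees, $2$ being inverted. This is the theorem of Brumfiel and Karoubi--Schlichting--Weibel \cite[\S6]{KSW}.

\begin{lemma}\label{lem:Hermitian}
The homomorphism $\gamma_h$ is an isomorphism.
\end{lemma}
\begin{proof}
The following discussion applies to both $Y$ and $T$. Let $\iota\colon W^\ast\to W_h^\ast$ be complexification. Let $\tau\colon W_h^\ast\to W^\ast$ be restriction of scalars, with the real part of the form. Let $\varsigma$ be the involution of $W_h^\ast$ given by conjugation.

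The real part of the standard Hermitian form on $\bbC$ is $\langle1,1\rangle$, so $\tau\iota=2$. The decomposition of bimodules $\bbC\otimes_\bbR\bbC\simeq\bbC\oplus\overline\bbC$ is orthogonal and positive definite, so $\iota\tau=1+\varsigma$. Since $\varsigma\iota=\iota$, it follows that $\iota$ identifies $W^n$ with the $(+1)$-eigenspace of $\varsigma$ on $W_h^n$. Since $\varsigma(\beta)=-\beta$, multiplication by $\beta$ exchanges the two eigenspaces. We obtain an isomorphism
$$W^n\oplus W^{n-2}\stackrel{\simeq}{\too}W_h^n\qquad(a,b)\mapsto\iota(a)+\beta\,\iota(b)\,.$$
Under these isomorphisms for $Y$ and $T$, the map $\gamma_h$ corresponds to $\gamma\oplus\gamma$.
\end{proof}

Thus $s\circ\gamma_h$ is a ring isomorphism from $B^\ast(X)$ to $KU^\ast(X(\bbC))[1/2]$. By homotopy invariance of topological $K$-theory, it is independent of $T$ and natural in $X$. It remains to compute it on a vector bundle $E$.

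The fibre of $E\boxtimes\overline E^\vee$ at a point $x\in T$ is $E_x\otimes\overline E_x^\vee$, with the Hermitian form
$$(e\otimes\overline\phi,\;e'\otimes\overline{\phi'})\mapsto\phi'(e)\,\overline{\phi(e')}\,.$$
A Hermitian metric on $E|_T$ identifies this bundle with $E\otimes E$, and the form with the one defined by the flip of the two factors. Its positive and negative parts are therefore $\mathrm{Sym}^2E$ and $\wedge^2E$. Hence
$$s\gamma_h([E])=[\mathrm{Sym}^2E]-[\wedge^2E]=\psi^2[E]\,.$$
The Adams operation $\psi^2$ is a multiplicative automorphism of the cohomology theory $KU[1/2]$. So $c_X:=(\psi^2)^{-1}\circ s\circ\gamma_h$ has all the required properties. This completes the proof of Theorem \ref{thm:main}.

\section{Proof of Theorems \ref{thm:lattice} and \ref{thm:cycles}}

\subsection*{Proof of Theorem \ref{thm:lattice}}
Let $H^\ast$ be either $B^\ast(-)_\bbQ$ or $K^{\mathrm{top}}_{-\ast}(-)_\bbQ$. Both are localizing invariants with external products. On varieties, both are multiplicatively identified with $KU^\ast(-)_\bbQ$, compatibly with the classes of perfect complexes; see Theorem \ref{thm:main}(iii) and \cite{Blanc}. In particular, both satisfy the K\"unneth formula for products of varieties, over the graded field $H^\ast(\bbC)$.

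Let $X$ and $X'$ be smooth and projective. Write $\int_X\colon H^\ast(X)\to H^\ast(\bbC)$ for the map induced by ${\bf R}\Gamma$. Given $E\in\perf(X\times X')$ with $[E]=\sum_ja_j\otimes b_j$, the Fourier--Mukai functor $\Phi_E$ acts by
\begin{equation}\label{eq:FM}
x\mapsto\sum_j\Big(\int_Xx\,a_j\Big)\,b_j\,.
\end{equation}
This follows from the naturality of external products: $\Phi_E$ is the external product with $E$, followed by ${\bf R}\Gamma(X,-\otimes-)$ in the first two variables.

Take $E=\cO_\Delta$, and choose the $b_j$ homogeneous and linearly independent. Then \eqref{eq:FM} is the identity. It follows that the $b_j$ form a basis of $H^\ast(X)$, and then that the $a_j$ do as well. Setting $x=1$ shows that the numbers $\int_Xa_j$ are the coordinates of $1$ in the basis $\{b_j\}$. Thus $\int_X$ is determined by the class of the diagonal. Consequently, the isomorphisms $c_X\otimes\bbQ$ commute with $\int_X$, and by \eqref{eq:FM} with all Fourier--Mukai functors.

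Now let $\cA\subset\perf_\dg(X)$ be admissible. The projection onto $\cA$ is a Fourier--Mukai functor. It induces idempotents of $B^n(X)$ and $K_{-n}^{\mathrm{top}}(X)[1/2]$, whose images are $B^n(\cA)$ and $K_{-n}^{\mathrm{top}}(\cA)[1/2]$. In particular, $B^n(\cA)$ is finitely generated. The isomorphism $c_X$ intertwines the two idempotents rationally, and hence on the torsion-free quotients. The resulting isomorphism is natural in $\cA$, because dg functors between geometric categories are given by Fourier--Mukai kernels. Blanc's Chern character $K^{\mathrm{top}}_\ast(-)\otimes\bbC\to HP_\ast(-)$ is invertible for $X$, and so for its summand $\cA$. This proves item (i).

For item (ii), it suffices by passing to summands to treat $\cA=\perf_\dg(X)$. Write $[\cO_\Delta]=\sum_ja_j\otimes b_j$. The argument for \eqref{eq:FM}, after tensoring with $\cB$, shows that $x\mapsto\sum_j(\mathrm{id}_\cB\otimes{\bf R}\Gamma)_\ast(x\,a_j)\otimes b_j$ is inverse to the external product.

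\subsection*{Proof of Theorem \ref{thm:cycles}}
A localizing invariant is additive, so it factors through the universal additive invariant \cite[\S2.3]{book}. Hence the map $B^0(C)\to B^0(\cA)$ induced by a perfect module $M$ depends additively on the class of $M$ in $K_0(\cA)$. Its value at $1$ is $[M]$.

Let $S$ be a connected affine $C$-variety with Weil restriction $Y$. Then $N(\cA\otimes_C\cO(S))=N\cA\otimes_R\cO(Y)$, and $Y(R)=S(C)$ is semialgebraically connected. By Proposition \ref{prop:points}, all the fibres of a perfect $\cA\otimes_C\cO(S)$-module have the same class in $B^0(\cA)$. So algebraically trivial classes map to zero.

When $\cA$ is proper, naturality shows that \eqref{eq:pairing} sends $([M],[M'])$ to the class of ${\bf R}\Hom(M,M')$ in $B^0(C)$. By additivity, this class is the Euler characteristic. This proves item (i).

By Theorem \ref{thm:main}(iii), we have $\mathrm{ch}(E)=0$ if and only if $[E]\in B^0(X)$ is torsion. By Lemma \ref{lem:Weil}, this holds if and only if a positive multiple of $E\boxtimes\overline E^\vee$ has trivial Witt class, before inverting $2$. In a $\bbQ$-linear triangulated category with duality, a form has trivial Witt class exactly when it is metabolic \cite[\S3]{Balmer}. This proves item (ii).

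\end{document}
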